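\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\calt}{c^{\operatorname{alt}}}

\title{Full symplectic fillings by arbitrary smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

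\begin{document}

\begin{abstract}
We prove that every compact domain in $\BR^4$ with smooth boundary and connected complement fills the full volume of a product of two closed surfaces. We also prove a packing theorem for arbitrary shapes. If a closed symplectic $4$-manifold is polarized by a curve of genus $g$ and self-intersection $m$, then $k$ equal copies of the domain fill its full volume whenever $cm\leq k\leq g^2/(cm)$, where $c$ depends only on the domain. Both ends of this range are sharp up to the constant. No assumption is made on the dynamics on the boundary, and the genus does not depend on the error in volume. We show by an example that this uniformity fails without smoothness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Full fillings by a single domain}

Throughout, a \textit{smooth domain} is a compact codimension $0$ submanifold of $\BR^4$ with smooth boundary. It may be disconnected. Given a smooth domain $W$ and a symplectic $4$-manifold $M$ of finite volume, set
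\begin{equation*}
p_k^W(M)\coloneqq\sup_r\frac{k\cdot\vol(rW)}{\vol(M)}\in[0,1],
\end{equation*}
where the supremum runs over all $r>0$ such that $k$ disjoint copies of $rW$ embed symplectically into $M$. If $p_1^W(M)=1$, we say that $W$ \textit{fully fills} $M$.

When $W$ is a ball, these numbers are well understood for large $k$. McDuff and Polterovich \cite{mp} observed that they tend to $1$. Biran \cite{bir97,bir99} discovered that in a closed rational $4$-manifold they are eventually equal to $1$. This phenomenon, called packing stability, was extended in \cite{bh,bho}. Edtmair \cite{edt} proved it for all compact connected $4$-manifolds with smooth boundary. In his theorem the \textit{target} is arbitrary, and its boundary may carry any characteristic flow. The pieces being packed are balls or ellipsoids.

This paper is about the reverse situation, in which the \textit{source} is arbitrary. The known constructions of full fillings mostly use toric symmetry of the source, which allows one to translate the problem into one about blow-ups; see for example \cite{cri,ev}. Even among toric shapes, Cristofaro-Gardiner, Magill and McDuff \cite{cmm} found some for which packing stability fails. One general statement does follow from \cite{edt}: after filling the complement of a domain in $\BC P^2$ by balls and blowing them up, one obtains a rational surface, tailored to the domain, which the domain fully fills. We show that there are standard targets which work for every smooth domain.

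Let $D(A)\subset\BC$ be the open disk of area $A$, and let $\Sigma_g(B)$ be the closed surface of genus $g$ and area $B$.

\begin{introthm}[Full fillings of products]
\label{thm:product}
Let $X\subset\BC\times D(A)$ be a smooth domain with connected complement in $\BR^4$. Then there exists $g_0$ such that, for all $g\geq g_0$ and all $B>0$,
\begin{equation*}
X \text{ embeds symplectically into } D(A)\times\Sigma_g(B)\quad\Longleftrightarrow\quad \vol(X)<AB.
\end{equation*}
In particular, $X$ fully fills $\Sigma_h(A)\times\Sigma_g(\vol(X)/A)$ for all $h\geq0$ and all $g\geq g_0$.
\end{introthm}

The essential point is that $g_0$ does not depend on $B$. This is the same distinction as the one between the theorems of McDuff--Polterovich and of Biran.

\subsection{Packings of polarized manifolds}

A closed connected symplectic $4$-manifold $(M,\omega)$ is \textit{polarized} by a connected embedded symplectic surface $C$ if $C$ is Poincar\'e dual to a positive multiple of $[\omega]$.

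\begin{introthm}[Packings by arbitrary shapes]
\label{thm:polarized}
Let $W$ be a smooth domain with connected complement. Then there exists $c=c(W)>0$ with the following property. If $M$ is polarized by a surface of genus $g$ and self-intersection number $m$, then
\begin{equation*}
p_k^W(M)=1\qquad\text{for all integers $k$ with}\qquad cm\leq k\leq\frac{g^2}{cm}.
\end{equation*}
\end{introthm}

A smooth complex surface of degree $d$ in $\BC P^3$ is polarized by a hyperplane section, for which $m=d$ and $g=(d-1)(d-2)/2$. After enlarging $c$, we obtain the following.

\begin{corollary*}
Let $W$ be a smooth domain with connected complement. Every smooth surface of degree $d\geq3$ in $\BC P^3$ is fully packed by $k$ equal copies of $W$ whenever $cd\leq k\leq d^3/c$.
\end{corollary*}

\subsection{Limits of the filling theorems}

In contrast to the case of balls, the range of $k$ in Theorem \ref{thm:polarized} is bounded from above. This cannot be avoided. For a positive integer $\beta$, the product $S^2(1)\times\Sigma_g(\beta)$ is polarized by a surface of genus $g$ and self-intersection $m=2\beta$, obtained by smoothing the union of one section and $\beta$ fibers.

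\begin{introthm}[Sharpness]
\label{thm:sharp}
Let $M=S^2(1)\times\Sigma_g(\beta)$ and $m=2\beta\leq g$.
\begin{enumerate}
\item For every smooth domain $W$ there is $c'=c'(W)>0$ such that $p_k^W(M)<1$ for $k<c'm$.
\item There is a star-shaped smooth domain $W$, independent of $g$ and $\beta$, such that $p_k^W(M)<1$ for $k>4g^2/m$.
\end{enumerate}
\end{introthm}

Ball packing stability fails for targets with rough boundary \cite{ch,edt}. Smoothness plays the same role for the source.

\begin{introthm}[Failure without smoothness]
\label{thm:rough}
There is a compact set $X\subset\BR^4$, consisting of a point and a sequence of disjoint star-shaped smooth domains converging to it, which does not fully fill $S^2(A)\times\Sigma_g(B)$ for any $A$, $B$ and $g$.
\end{introthm}

Theorem \ref{thm:product} applies to arbitrarily small smooth neighbourhoods of this set. The genus which is needed therefore tends to infinity as the error in volume tends to zero.

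\subsection{Overview of the proofs and outline of the paper}

Consider first a domain of the form
\begin{equation}
\label{eq:subgraph}
S(H)\coloneqq\{(z,w)\in\BC\times F\mid\pi|z|^2\leq H(w)\},
\end{equation}
where $F$ is a sphere and $H$ is a positive function on $F$. Its boundary is the mapping torus of the time-$1$ map $\varphi_H$. By Banyaga's theorem \cite{ban}, $\varphi_H$ is a product of some number $g$ of commutators. Such a factorization defines a flat $F$-bundle over a surface of genus $g$ with one boundary circle. The symplectic form on this bundle is the sum of the fiberwise form and an area form on the base, and the latter can be taken as small as we please. Gluing the bundle to $S(H)$ gives a closed manifold with almost the same volume as $S(H)$. It is a ruled surface, and symplectic forms on ruled surfaces are standard.

A general domain $X$ is not of the form \eqref{eq:subgraph}. We enclose it in some $S(H)$ and then remove almost all of the excess volume by pushing the boundary of $S(H)$ inwards along a long ellipsoid, which is supplied by Edtmair's construction. The ellipsoid depends on the error in volume in an uncontrolled way. However, the return map on the new boundary depends only on its two widths, and these stay in a compact set. The remaining difficulty is that the new return map develops corners as the error tends to zero. A rescaling argument shows that a corner costs only a bounded number of commutators.

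In Section \ref{sec:commutators} we prove the bound on commutator length. Section \ref{sec:hulls} constructs the dented domains, and Section \ref{sec:caps} closes them up by flat bundles. Theorems \ref{thm:product} and \ref{thm:polarized} are proved in Section \ref{sec:fillings}, and Theorems \ref{thm:sharp} and \ref{thm:rough} in Section \ref{sec:obstructions}.

The link between symplectic packing and the perfectness of Hamiltonian diffeomorphism groups is due to Edtmair \cite{edt,edtb}. Flat symplectic bundles built from commutators go back to Kotschick and Morita \cite{km}. Handles were used to construct symplectic embeddings by Guth \cite{gut}. A single handle, carrying a commutator, is used in \cite{oai} to pack balls into toric fibrations. The proof of Theorem \ref{thm:sharp}(2) is a symplectic version of P\'olya's argument for the eigenvalues of tiling domains \cite{pol}.

\subsection{Discussion and open problems}

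Our results are four-dimensional, and they take the main construction of \cite{edt} as an input. They do not answer the question raised at the end of that paper, namely whether packing stability can fail for rough domains in higher dimensions. The constants $g_0$ and $c$ are not effective.

The domain in Theorem \ref{thm:sharp}(2) has large systolic ratio and is far from convex. This leads to the following question.

\begin{question}
Let $W$ be a convex smooth domain. Is $p_k^W(M)=1$ for every closed connected $M$ and all sufficiently large $k$?
\end{question}

By the argument in Section \ref{sec:obstructions}, a positive answer would imply the inequality $T_{\min}(W)^2\leq4\vol(W)$ for convex domains, where $T_{\min}$ is the least action of a closed characteristic.

\section{Commutator length and corners}
\label{sec:commutators}

In this section we show that smoothing a corner of a radial Hamiltonian at finer and finer scales changes the commutator length by a bounded amount.\\

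We write $\varphi_H$ for the time-$1$ map of the vector field defined by $\iota_{X_H}\omega=dH$. Let $U$ be an open surface with an area form. Let $\Ham_c(U)$ be the group generated by compactly supported Hamiltonians, and let $\Ham_c^0(U)$ be the subgroup generated by those with total integral zero. If $U$ is a disk, the total integral depends only on the time-$1$ map and defines the Calabi homomorphism. We write $\cl_U(\varphi)$ for the least number of commutators in $\Ham_c(U)$ whose product is $\varphi$. A conjugate of a commutator is a commutator. Hence commutators occurring anywhere in a product can be collected at one end.

\begin{lemma}
\label{lem:compact}
Let $U'\Subset U$ be connected open sets. Then $\cl_U$ is bounded on every $C^\infty$ compact subset of $\Ham_c^0(U')$.
\end{lemma}

\begin{proof}
By Banyaga's theorem \cite{ban}, the group $\Ham_c^0(U')$ is perfect, so $\cl_U$ is finite on it. By \cite[Theorem 2.1]{edt}, which is proved in \cite{edtb}, the function $\cl_U$ is bounded on a $C^\infty$ neighbourhood of the identity in $\Ham_c^0(U')$. Since $\cl_U$ is subadditive, it is locally bounded.
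\end{proof}

Fix a smooth function $\kappa:\BR\rightarrow[0,\infty)$ such that
\begin{equation*}
\kappa(x)=0\ \text{ for } x\leq\tfrac12,\qquad\kappa(x)=x\ \text{ for } x\geq1,\qquad\int_0^1\kappa\,dx=\tfrac12.
\end{equation*}
Set $C_\kappa\coloneqq\sup|\kappa(x)-x_+|$, where $x_+=\max\{x,0\}$. We abbreviate $a=\pi|w|^2$ for $w\in\BC$. For $\lambda,c>0$ and $0<\sigma\leq c/4$, define
\begin{equation*}
K_{\lambda,c,\sigma}(w)\coloneqq\lambda\sigma\,\kappa\Big(\frac{c-a}{\sigma}\Big).
\end{equation*}
This function is compactly supported in $D(c)$. It agrees with $\lambda(c-a)$ for $a\leq c-\sigma$, and
\begin{equation}
\label{eq:K}
|K_{\lambda,c,\sigma}-\lambda(c-a)_+|\leq C_\kappa\lambda\sigma,\qquad\int K_{\lambda,c,\sigma}\,\omega=\frac{\lambda c^2}{2}.
\end{equation}

\begin{lemma}
\label{lem:corner}
For every compact set $I\subset(0,\infty)$ there exists $N$ with the following property. Let $\lambda\in I$, let $\sigma_0\leq c/4$, and let $\sigma=2^{-n}\sigma_0$ for some $n\geq0$. Then the time-$1$ map of $K_{\lambda,c,\sigma}-K_{\lambda,c,\sigma_0}$ is a product of $N$ commutators in $\Ham_c(\{c-3\sigma_0<a<c\})$.
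\end{lemma}

\begin{proof}
Set $\sigma_j=2^{-j}\sigma_0$ and $q(x)=\kappa(x)-2\kappa(x/2)$. The function $q$ is supported in $[\frac12,2]$ and has integral zero. The Hamiltonian in question is the sum of the Poisson commuting Hamiltonians
\begin{equation*}
K_{\lambda,c,\sigma_j}-K_{\lambda,c,\sigma_{j-1}}=\lambda\sigma_j\,q\Big(\frac{c-a}{\sigma_j}\Big),\qquad1\leq j\leq n.
\end{equation*}
The $j$-th summand is compactly supported in the annulus $U_j=\{\sigma_j/3<c-a<5\sigma_j/2\}$. In the coordinates $x=(c-a)/\sigma_j$ and $\theta\in\BR/\BZ$, this annulus is $(\frac13,\frac52)\times\BR/\BZ$ with area form $\sigma_j\,d\theta\wedge dx$. The flow of the $j$-th summand is thus the flow of $\lambda q(x)$ with respect to $d\theta\wedge dx$, which depends neither on $j$ nor on $c$. By Lemma \ref{lem:compact}, its time-$1$ map is a product of $N_0$ commutators in $\Ham_c(U_j)$, where $N_0$ depends only on $I$.

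The annuli $U_j$ with $j$ in a fixed residue class modulo $3$ are pairwise disjoint. A product of commutators supported in pairwise disjoint sets is a single commutator. Hence $N=3N_0$ has the desired property.
\end{proof}

\section{Fibered hulls}
\label{sec:hulls}

The main result of this section is Proposition \ref{prop:hull}. It encloses a smooth domain in a manifold of almost the same volume whose boundary is the mapping torus of a map with controlled commutator length.\\

Let $F=S^2(A)$ be the sphere obtained from the closure of $D(A)$ by collapsing the boundary to a point $\infty$. The function $a$ is smooth on $F$. A \textit{block} is a compact symplectic $4$-manifold $Z$, together with the structure of a smooth sphere bundle over the closed disk, such that the characteristic foliation on $\partial Z$ is transverse to the fibers and one fiber in $\partial Z$ is identified symplectically with $F$. The characteristic foliation induces a \textit{return map} $f:F\rightarrow F$. If $f(p)=p$, a \textit{spanning disk} at $p$ is an embedded symplectic disk in $Z$ which meets $\partial Z$ transversely and precisely in its boundary, this boundary being the closed characteristic through $p$.

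We compute return maps as follows. Let $\gamma_u(t)$ be a smooth family of embedded curves in $\BC$ and let $u$ be a function on $F$. On the hypersurface parametrized by $(t,w)\mapsto(\gamma_{u(w)}(t),w)$, the symplectic form restricts to
\begin{equation}
\label{eq:transport}
\omega_F+\nu(t,u(w))\,du\wedge dt,\qquad\nu=\omega_{\BC}(\partial_u\gamma,\partial_t\gamma).
\end{equation}
The characteristics therefore follow the flow of a time dependent Hamiltonian which is a function of $u$. The total transport is $\varphi_{\alpha\circ u}$, where $\alpha(u)$ is the signed area swept out by the curves. In particular, the domain $S(H)$ in \eqref{eq:subgraph} is a block with return map $\varphi_H$ and volume $\int_FH\omega_F$.

\subsection{Ellipsoids attached to the boundary}

Let $0<c<b$ and $\Lambda>0$. Pick $x_0>\sqrt{\Lambda/\pi}$ and consider the half plane $P=\{\operatorname{Re}z\leq x_0\}$. Define
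\begin{equation*}
R(\Lambda,b,c)\coloneqq\Big\{\frac{\pi|z|^2}{\Lambda}+\frac{\pi|w|^2}{b}\leq1\Big\}\cup\big([0,x_0]\times\overline{D(c)}\big)\subset P\times\BC.
\end{equation*}
This is an ellipsoid with one ribbon attached. It is the ribbon complex denoted by $E(\Lambda,b;c,1)$ in \cite[Example 5.1]{edt}. We call $\{x_0\}\times\overline{D(c)}$ its \textit{free end}. We use Edtmair's filling theorem in the following form.

\begin{proposition}[\cite{edt}]
\label{prop:edtmair}
Let $Y$ be a compact connected symplectic $4$-manifold with smooth boundary. There is an open dense subset of $\partial Y$ such that the following holds for every closed symplectic disk $\widetilde\Delta$ contained in it. There exist $b_0>0$ and a sequence of symplectic embeddings $R(\Lambda_i,b_i,c_i)\hookrightarrow Y$ with
\begin{equation*}
b_i\rightarrow b_0,\qquad c_i\rightarrow b_0,\qquad\tfrac12\Lambda_ib_i\rightarrow\vol(Y).
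\end{equation*}
Each embedding meets $\partial Y$ transversely and precisely in the free end, and it maps the free end into $\widetilde\Delta$.
\end{proposition}

Since the statement in \cite{edt} does not record the free end, we explain how to read it off. In \cite[\S8]{edt}, the manifold $Y$ is cut into pieces which admit $\partial$-tame packings, so $Y$ admits one by \cite[Lemma 6.2]{edt}. This means that $Y$ is filled up to arbitrarily small error by connected ribbon complexes of balls and polydisks, with the single free end $\widetilde\Delta$, whose widths are bounded away from zero. The proof of \cite[Theorem 5.4]{edt} fills each ball and polydisk by an ellipsoid of a common width $b_0$, which depends only on this lower bound. It joins these ellipsoids by ribbons of width arbitrarily close to $b_0$, one inside each of the given ribbons, and this includes the free one. Finally, \cite[Lemma 5.6]{edt} with $n=1$ merges them into one ellipsoid with one free ribbon.

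By the coisotropic neighbourhood theorem (see \cite{got} and \cite[Remark 5.3]{edt}), each of these embeddings extends to a symplectic embedding of a neighbourhood of $R(\Lambda,b,c)$ in $P\times\BC$ which maps boundary to boundary.

\begin{lemma}
\label{lem:dent}
Let $K:\BC\rightarrow[0,\infty)$ be smooth and compactly supported in $D(c)$, and assume that $K\leq\Lambda(1-a/b)$ on $D(c)$. Then every neighbourhood of $R(\Lambda,b,c)$ in $P\times\BC$ contains a compact region, which we call a dent, with the following properties.
\begin{enumerate}
\item The dent has volume $\int K\omega$. Its intersection with $\partial P\times\BC$ lies as close to the free end as we wish.
\item Removing the dent replaces $\partial P\times\BC$ by a smooth hypersurface on which the transport along characteristics is $\varphi_K^{-1}$.
\item The dent can be shrunk away through dents associated to the functions $sK$, $s\in[0,1]$.
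\end{enumerate}
\end{lemma}

\begin{proof}
The given neighbourhood contains $\mathcal N\times\overline{D(c)}$ for some neighbourhood $\mathcal N\subset P$ of the segment $[0,x_0]$. Choose a smooth family of properly embedded curves $\gamma_u\subset P$, $0\leq u\leq\Lambda$, such that $\gamma_0=\partial P$, all $\gamma_u$ agree with $\partial P$ outside a short interval around $x_0$, and the region $\Omega_u$ between $\gamma_u$ and $\partial P$ satisfies
\begin{equation*}
\area(\Omega_u)=u,\qquad\Omega_u\subset\mathcal N\cup\overline{D(u)}.
\end{equation*}
To obtain such a family, first push a thin finger along the segment inside $\mathcal N$ until it contains the origin. Then inflate its tip to a growing round disk centered at the origin, rounding the two corners inside $\mathcal N$. Finally, parametrize the family by area.

The dent is the closure of $\{(z,w)\mid z\in\Omega_{K(w)},\ K(w)>0\}$. It lies in the union of $\mathcal N\times\overline{D(c)}$ and the ellipsoid because $K\leq\Lambda(1-a/b)$. The curves $\gamma_u$, oriented as the boundary of the remaining region, sweep out the signed area $-u$. Assertion (2) thus follows from \eqref{eq:transport}, and the other assertions are clear.
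\end{proof}

\subsection{Construction of the hull}

Fix numbers $A'<A_0<A_1$. Let $(h^s)_{s\in\BR}$ be the flow of a Hamiltonian which is compactly supported in $D(A_0)$ and has integral $1$.

\begin{proposition}
\label{prop:hull}
Let $X\subset\BC\times D(A')$ be a smooth domain of volume $v$ with connected complement. Then there exist $N\geq1$ and a sequence of positive numbers $\delta\rightarrow0$ with the following property. For every $A\geq A_1$ and every $\delta$ in the sequence, there is a block $Z$ with fiber $F=S^2(A)$ such that
\begin{equation*}
X\overset{s}{\hookrightarrow}\interior Z,\qquad\vol(Z)=v+\delta A.
\end{equation*}
Its return map $f$ is the identity near $0$ and near $\infty$, and the following holds.
\begin{enumerate}
\item There is a spanning disk at $\infty$ of area $\delta$ which is disjoint from $X$. Moreover, $f\in\Ham_c(D(A_0))$ and $\cl_{D(A_0)}(h^{-v}f)\leq N$.
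\item If $A=A_1$, there is a spanning disk at $0$ of area $v/A+\delta$ which is disjoint from $X$. Moreover, $\cl_{F\setminus\{0\}}(f)\leq N$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an ambient domain.} Set $B_0=v/A_1$. Let $G_1(a)$ be a smooth non-increasing function on $[0,A_0]$ which equals $B_0$ near $0$ and equals $A_0-a$ near $A_0$. After an area preserving change of the coordinate $w$, the projection of $X$ to the $w$-plane lies in a closed disk in $D(A_0)$ which is disjoint from the ray $\BR_{\geq0}$. Choose a large function $G_2\geq0$, compactly supported in $D(A_0)\setminus\BR_{\geq0}$, such that $X$ lies in the interior of
\begin{equation*}
T\coloneqq\{(z,w)\in\BC\times\overline{D(A_0)}\mid\pi|z|^2\leq G(w)\},\qquad G\coloneqq G_1+G_2.
\end{equation*}
The boundary of $T$ is smooth, because near $a=A_0$ it is a round sphere. Extend $G$ by zero to $F$. Fix $\sigma_0\leq A_0/4$ such that $G=(A_0-a)_+$ on $\{a\geq A_0-3\sigma_0\}$.

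The manifold $Y\coloneqq T\setminus\interior X$ is connected and has smooth boundary. Apply Proposition \ref{prop:edtmair} to it, with a disk of the form
\begin{equation*}
\widetilde\Delta=\{(\sqrt{G(w)/\pi}\,e^{i\theta_0},w)\mid w\in\Delta\}.
\end{equation*}
Here $\Delta$ is a small closed disk, which we take inside an open disk $\Delta'\Subset D(A_0-3\sigma_0)\setminus\BR_{\geq0}$. Let $\chi:F\rightarrow[0,1]$ vanish near $\Delta$ and equal $1$ outside a compact subset of $\Delta'$. Set $j\coloneqq\int(1-\chi)\omega>0$. None of these choices depends on $A$.

\emph{Step 2: the block.} Consider one of the embeddings $R(\Lambda,b,c)\hookrightarrow Y$ with $c\geq b_0/2$, and set $\lambda=\Lambda/b$. Let $\sigma_0'=b_0/8$. Choose $\sigma'=2^{-n'}\sigma_0'$ with $C_\kappa\sigma'\leq b-c$. By \eqref{eq:K}, the function $K\coloneqq K_{\lambda,c,\sigma'}$ satisfies the hypothesis of Lemma \ref{lem:dent}. Set
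\begin{equation*}
\varepsilon\coloneqq\vol(Y)-\frac{\lambda c^2}{2}>0,\qquad\delta\coloneqq\varepsilon/j.
\end{equation*}
Along the sequence of embeddings, $\delta$ tends to $0$ and $(\lambda,c)$ tends to $(2\vol(Y)/b_0^2,b_0)$.

For $\sigma\leq\sigma_0$, let $G_\sigma\coloneqq G+K_{1,A_0,\sigma}-(A_0-a)_+$. This is a smooth non-negative function with the same integral as $G$. Choose $\sigma=2^{-n}\sigma_0$ with $C_\kappa\sigma\leq\delta$ and define
\begin{equation*}
H\coloneqq G_\sigma+\delta\chi.
\end{equation*}
Then $H$ is positive and $H\geq G$, with equality near $\Delta$. Thus $S(H)$ contains $T$, and the two have the same boundary near $\widetilde\Delta$.

Let $Z$ be obtained from $S(H)$ by removing the dent associated to $K$. We take the dent so close to the image of $R(\Lambda,b,c)$ that it is disjoint from $X$ and meets $\partial T$ only near $\widetilde\Delta$. Shrinking the dent deforms $Z$ to $S(H)$ through manifolds whose boundaries have a common global surface of section. Hence $Z$ is a block. Its volume is
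\begin{equation}
\label{eq:hull_volume}
\vol(Z)=\int H\omega-\int K\omega=v+\varepsilon+\delta(A-j)=v+\delta A.
\end{equation}
The free end determines an area preserving embedding $\iota:\overline{D(c)}\rightarrow\Delta$. By Lemma \ref{lem:dent}, for a suitable identification of a boundary fiber with $F$, the return map is
\begin{equation*}
f=\varphi_H\circ\varphi_{\iota_*K}^{-1}.
\end{equation*}
The function $H$ equals $B_0+\delta$ near $0$, and $H-\delta$ is compactly supported in $D(A_0)$. Thus $f$ lies in $\Ham_c(D(A_0))$ and is the identity near both poles.

\emph{Step 3: spanning disks.} The disk $\overline{D(\delta)}\times\{\infty\}$ is a spanning disk at $\infty$. It is disjoint from $T$, and hence from $X$.

The corresponding disk at $0$ may meet the dent, so we move it. The half space $\{w\in\BR_{\geq0}\}$ is disjoint from $X$. It intersects the dent in a compact subset $\Xi$ of
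\begin{equation*}
O\coloneqq\{(z,x)\in\BC\times\BR_{\geq0}\mid\pi|z|^2<G_1(\pi x^2)\}.
\end{equation*}
Since $G_1$ is non-increasing, $O$ projects onto $D(B_0)$, and the fiber of $O$ over each point of $D(B_0)$ is an interval of the form $[0,x(z))$. By a partition of unity, there is a smooth function $\xi\geq0$, compactly supported in $D(B_0)$, whose graph over $D(B_0)$ lies in $O$ and passes strictly above $\Xi$. Consider the disk
\begin{equation*}
\{(z,\xi(z))\mid\pi|z|^2\leq B_0+\delta\}.
\end{equation*}
Since $\xi$ is real valued, this disk is symplectic and has area $B_0+\delta$. It is a spanning disk at $0$, and it is disjoint from $X$.

\emph{Step 4: commutator length.} Fix an area preserving embedding $\iota_0$ of a disk of area slightly larger than $b_0$ into $\Delta'$. For late terms of the sequence, $\iota$ and $\iota_0|_{\overline{D(c)}}$ differ by an element of $\Ham_c(\Delta')$. Replacing $\iota$ by $\iota_0$ therefore changes $f$ by one commutator. Now apply Lemma \ref{lem:corner} twice, once to $K$ and once to $G_\sigma$. In the second case, note that $H$ is radial on the annulus where the smoothing takes place. We find that, up to a bounded number of commutators in $\Ham_c(D(A_0)\setminus\{0\})$, the map $f$ is equal to
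\begin{equation*}
f_0\coloneqq\varphi_{G_{\sigma_0}+\delta\chi}\circ\varphi_{(\iota_0)_*K_{\lambda,c,\sigma_0'}}^{-1}.
\end{equation*}
The map $f_0$ depends smoothly on the parameters $(\delta,\lambda,c)$, which converge.

To regard $f_0$ as an element of $\Ham_c(D(A_0))$, we subtract the constant $\delta$ from the first Hamiltonian. By \eqref{eq:K} and \eqref{eq:hull_volume}, the Calabi invariant is $\vol(Z)-\delta A=v$. Thus the maps $h^{-v}f_0$ have Calabi invariant zero. They are supported in a fixed compact set and lie in a compact family which does not depend on $A$. Lemma \ref{lem:compact} gives the bound in (1).

To regard $f_0$ as an element of $\Ham_c(F\setminus\{0\})$, we subtract $B_0+\delta$ instead. The Calabi invariant is then $v-AB_0$, which vanishes for $A=A_1$. Lemma \ref{lem:compact} gives the bound in (2).
\end{proof}

\section{Flat caps}
\label{sec:caps}

In this section we close up a collection of blocks by a flat bundle, and we identify the result.\\

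We first describe the model. Let $m\geq0$ be an integer and let $e,A>0$. Choose an area form $\tau$ of total area $1$ on $\Sigma_g$ and a circle bundle over $\Sigma_g$ with a connection form $\alpha$ satisfying $d\alpha=-m\tau$. Equip the product of this bundle with the interval $\{0\leq a\leq A\}$ with the symplectic form
\begin{equation}
\label{eq:model}
(e+m(A-a))\,\tau+da\wedge\alpha,
\end{equation}
and collapse the circles at $a=0$ and $a=A$. The result is a ruled surface. Its section $\{a=A\}$ has area $e$ and self-intersection $-m$. Let $V(g,m,A,e)$ denote the complement of this section. For $m=0$, we take the trivial connection, so that $V(g,0,A,e)=D(A)\times\Sigma_g(e)$.

\begin{proposition}
\label{prop:cap}
Let $p\in F=S^2(A)$. Let $Z_1,\dots,Z_n$ be blocks with return maps $f_i\in\Ham_c(F\setminus\{p\})$ and with spanning disks $S_i$ at $p$. Assume that $f_1\cdots f_n$ is a product of $g\geq1$ commutators in $\Ham_c(F\setminus\{p\})$, and that
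\begin{equation}
\label{eq:degree}
\sum_i\big(\vol(Z_i)-A\cdot\area(S_i)\big)=\frac{mA^2}{2}
\end{equation}
for an integer $m\geq0$. Then, for every $e>\sum_i\area(S_i)$, every compact subset of $\bigsqcup_i(\interior Z_i\setminus S_i)$ embeds symplectically into $V(g,m,A,e)$.
\end{proposition}

\begin{proof}
\emph{Step 1: gluing.} Let $\Sigma$ be the surface of genus $g$ with $n$ boundary circles. The factorization of $f_1\cdots f_n$ defines a flat $F$-bundle $E\rightarrow\Sigma$ with holonomy in $\Ham_c(F\setminus\{p\})$. We arrange that the holonomy around the $i$-th boundary circle, traversed against the boundary orientation, is $f_i$. The form $\omega_F$ induces a closed $2$-form on $E$. Add to it the pullback of an area form on $\Sigma$ of total area
\begin{equation*}
\eta\coloneqq e-\sum_i\area(S_i).
\end{equation*}
This makes $E$ a symplectic manifold of volume $\eta A$. The point $p$ defines a symplectic section of area $\eta$.

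The $i$-th boundary component of $E$ and the boundary of $Z_i$ are both the mapping torus of $f_i$, with opposite orientations and with the same $2$-form. By \cite{got}, we can glue the blocks to $E$. We obtain a closed symplectic manifold $(Q,\omega)$, which is smoothly a sphere bundle over $\Sigma_g$.

The disks $S_i$ and the section of $E$ fit together to a surface $S$ of genus $g$ and area $e$. It may have corners along the closed characteristics through $p$. At such a corner, the two tangent planes are spanned by the characteristic direction and by transverse vectors pointing to the same side of the hypersurface. Convex combinations of these vectors again span symplectic planes with the characteristic direction. We can therefore smooth $S$, keeping it symplectic and disjoint from the given compact set.

A fiber of $E$ is a symplectic sphere of area $A$ which meets $S$ once, positively and $\omega$-orthogonally. The classes of $S$ and of the fiber form a basis of $H_2(Q)$. Expressing $[\omega]$ in this basis gives
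\begin{equation*}
\vol(Q)=Ae-\tfrac12A^2\,(S\cdot S).
\end{equation*}
On the other hand, $\vol(Q)=\sum_i\vol(Z_i)+\eta A$. Thus \eqref{eq:degree} implies $S\cdot S=-m$.

\emph{Step 2: identification.} It remains to show that $(Q,\omega,S)$ is symplectomorphic to the model with its section $\{a=A\}$. Choose an $\omega$-tame almost complex structure $J$ for which $S$ and a fiber of $E$ are holomorphic. Since $g\geq1$, every spherical homology class is a multiple of the fiber class, so no bubbling occurs in this class. Hence the $J$-spheres in the fiber class are the fibers of a smooth fibration $\pi:Q\rightarrow S$ \cite{gro,mcd}. By positivity of intersections, $S$ is a section.

An oriented sphere bundle with a section is determined by the self-intersection of the section. We can therefore transport \eqref{eq:model} to a symplectic form $\omega'$ on $Q$, identifying $S$ with $\{a=A\}$. The forms $\omega$ and $\omega'$ are cohomologous, induce the same orientation, and are positive on $S$ and on the fibers of $\pi$. For all $r\geq0$, the forms $\omega+r\pi^*\tau$ and $\omega'+r\pi^*\tau$ are symplectic. For large $r$, the line segment between them consists of symplectic forms. Thus $\omega$ and $\omega'$ are connected by a path of symplectic forms which are non-degenerate on $S$.

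We now use relative inflation \cite[Theorem 1.2.12]{mo}. On a ruled $4$-manifold, two cohomologous symplectic forms which are connected by such a path are also connected by a path of \textit{cohomologous} symplectic forms which are non-degenerate on $S$. By Moser's argument, there is a symplectomorphism $(Q,\omega)\rightarrow(Q,\omega')$ which maps $S$ to a surface isotopic to $S$ through symplectic surfaces. Such an isotopy extends to an ambient symplectic isotopy \cite[Proposition 4]{aur}. Hence $Q\setminus S$ is symplectomorphic to $V(g,m,A,e)$.
\end{proof}

\section{Proofs of the filling theorems}
\label{sec:fillings}

In this section we prove Theorems \ref{thm:product} and \ref{thm:polarized}.

\begin{proof}[Proof of Theorem \ref{thm:product}]
The volume inequality is clearly necessary. For the converse, set $v=\vol(X)$ and choose $A'<A_0<A_1=A$ with $X\subset\BC\times D(A')$. Let $g_0$ be the number $N$ from Proposition \ref{prop:hull}.

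Suppose that $g\geq g_0$ and $B>v/A$. Choose $\delta<B-v/A$ in the sequence from Proposition \ref{prop:hull}, and consider the block $Z$ together with its spanning disk at $0$. This disk has area $v/A+\delta$, and $\vol(Z)=v+\delta A$. Hence \eqref{eq:degree} holds with $m=0$. By Proposition \ref{prop:cap}, the domain $X$ embeds into $V(g,0,A,B)=D(A)\times\Sigma_g(B)$.

For the last assertion, multiply the symplectic forms by $v/(AB)$, include the resulting disk into $\Sigma_h(A)$, and let $B$ decrease to $v/A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polarized}]
Set $v=\vol(W)$, choose $A'<A_0<A_1$ with $W\subset\BC\times D(A')$, and let $c_1\coloneqq A_1^2/(2v)$.

\emph{Step 1.} We show that there is $c_2=c_2(W)$ such that $p_k^W(M)=1$ whenever
\begin{equation}
\label{eq:narrow}
c_1m\leq k\leq4c_1m\qquad\text{and}\qquad g\geq c_2m.
\end{equation}
Define $A$ by $kv=mA^2/2$. Then $A\in[A_1,2A_1]$. Let $Z$ be a block as in Proposition \ref{prop:hull}, with return map $f$ and with its spanning disk at $\infty$.

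We need one further block. Let $\sigma_1=A_1/4$ and choose $\sigma=2^{-n}\sigma_1$ with $C_\kappa\sigma<\delta$. The function
\begin{equation*}
H'\coloneqq\delta+(A-a)-K_{1,A,\sigma}
\end{equation*}
is smooth and positive on $F$. The block $Z'\coloneqq S(H')$ has volume $\delta A$ and a spanning disk at $\infty$ of area $\delta$. Since $A-a$ generates a full rotation, its return map is $f'=\varphi_{K_{1,A,\sigma}}^{-1}$. This is an element of $\Ham_c(D(A))$ with Calabi invariant $-A^2/2$.

By Lemma \ref{lem:corner}, we may replace $\sigma$ by $\sigma_1$ at the cost of a bounded number of commutators. After rescaling $D(A)$ to $D(1)$, the maps $h^{A^2/2}\varphi_{K_{1,A,\sigma_1}}^{-1}$ with $A\in[A_1,2A_1]$ form a compact family with Calabi invariant zero and with supports in a fixed compact set. By Lemma \ref{lem:compact}, we may enlarge $N$, independently of $A$ and $\delta$, so that
\begin{equation*}
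\cl_{D(A)}(h^{-v}f)\leq N\qquad\text{and}\qquad\cl_{D(A)}(h^{A^2/2}f')\leq N.
\end{equation*}
Since $kv-mA^2/2=0$, the powers of $h$ cancel in $f^k(f')^m$. Therefore
\begin{equation*}
\cl_{D(A)}\big(f^k(f')^m\big)\leq(k+m)N\leq c_2m,\qquad c_2\coloneqq(4c_1+1)N.
\end{equation*}

Apply Proposition \ref{prop:cap} to $k$ copies of $Z$ and $m$ copies of $Z'$. The left hand side of \eqref{eq:degree} equals $kv=mA^2/2$, as required. Since $\delta$ is arbitrarily small, $k$ disjoint copies of $W$ embed into $V(g,m,A,e)$ for every $e>0$.

Scale the symplectic form of $M$ so that the polarizing surface has area $mA+e$. By the theorem of Biran \cite{bir01} and Opshtein \cite{ops}, the manifold $M$ then contains the standard open disk bundle over this surface with fibers of area $A+e/m$. This bundle carries the form \eqref{eq:model}, and $V(g,m,A,e)$ is the subset $\{a<A\}$. The volume of $M$ is $m(A+e/m)^2/2$, which tends to $kv$ as $e\rightarrow0$. Hence $p_k^W(M)=1$.

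\emph{Step 2.} We reach larger values of $k$ by changing the polarization. Let $C$ be the polarizing surface. Its normal bundle has a section with $m$ positive transverse zeros, which we may take to be complex linear in suitable Darboux coordinates near the zeros. Take the graphs of $n$ distinct small multiples of this section, and smooth the resulting $m$ ordinary $n$-fold points. This gives a connected symplectic surface in the class $n[C]$. It polarizes $M$ and has self-intersection $n^2m$. By the adjunction formula, its genus is at least $n(g-1)+1$.

Let $c\coloneqq\max\{2,c_1,4c_2^2/c_1\}$, and suppose that $cm\leq k\leq g^2/(cm)$. Then $g\geq2$. Choose $n\geq1$ with
\begin{equation*}
c_1n^2m\leq k<c_1(n+1)^2m\leq4c_1n^2m.
\end{equation*}
We have
\begin{equation*}
c_2nm\leq c_2\sqrt{km/c_1}\leq\frac{c_2\,g}{\sqrt{c\,c_1}}\leq\frac g2\leq g-1.
\end{equation*}
Hence the genus of the new surface is at least $c_2n^2m$, and \eqref{eq:narrow} holds for it. Step 1 now gives $p_k^W(M)=1$.
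\end{proof}

\section{Obstructions}
\label{sec:obstructions}

In this section we prove Theorems \ref{thm:sharp} and \ref{thm:rough}.\\

We use Hutchings' alternative ECH capacities $\calt_k$ \cite{hut}. They are non-decreasing in $k$, monotone under symplectic embeddings, and homogeneous of degree one in the symplectic form. They satisfy
\begin{equation*}
\calt_{k+\ell}(X\sqcup X')\geq\calt_k(X)+\calt_\ell(X').
\end{equation*}
For a smooth domain $X$, we have $\calt_k(X)=2\sqrt{k\vol(X)}+o(\sqrt k)$. For a star-shaped smooth domain $W$, we have $\calt_1(W)\geq T_{\min}(W)$.

The next lemma is an explicit case of the bound on the error term for closed manifolds with $b_2^+=1$; compare \cite{bei}.

\begin{lemma}
\label{lem:ruled}
For all $k\geq1$, we have $\calt_k\big(S^2(A)\times\Sigma_g(B)\big)\leq2\sqrt{kAB}+(g+1)A+B$.
\end{lemma}

\begin{proof}
Consider the class $\Gamma=p[S^2]+q[\Sigma_g]$ with
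\begin{equation*}
p=g+\big\lceil\sqrt{kB/A}\,\big\rceil,\qquad q=\big\lceil\sqrt{kA/B}\,\big\rceil.
\end{equation*}
Then
\begin{equation*}
\ell\coloneqq\tfrac12\big(\Gamma\cdot\Gamma+\langle c_1,\Gamma\rangle\big)=q(p+1-g)+p\geq k.
\end{equation*}
By the wall crossing formula \cite{ll}, the Seiberg--Witten invariant of $\Gamma$ in the symplectic chamber is $\pm(q+1)^g\neq0$. By \cite[Theorem 17]{hut}, this implies that $\calt_\ell$ is at most the area $pA+qB$ of $\Gamma$.
\end{proof}

Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs} proved that the systolic ratio of star-shaped domains is unbounded. We can therefore fix a star-shaped smooth domain $W_*$ with $T_{\min}(W_*)^2\geq16\vol(W_*)$. If $X$ is a disjoint union of $k$ equal rescaled copies of $W_*$, then
\begin{equation}
\label{eq:excess}
\calt_k(X)\geq4\sqrt{k\vol(X)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
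Suppose that $W$ contains a ball of width $w$ and that $p_k^W(M)=1$. Then $M$ contains balls of every width less than $w\sqrt{\beta/(k\vol(W))}$. By the non-squeezing theorem \cite{gro}, the Gromov width of $M$ is at most $1$. Hence $k\geq w^2\beta/\vol(W)$, which proves (1).

Now take $W=W_*$ and suppose that $p_k^W(M)=1$. By \eqref{eq:excess} and Lemma \ref{lem:ruled},
\begin{equation*}
4\sqrt{k\beta}\leq2\sqrt{k\beta}+g+1+\beta.
\end{equation*}
Since $2\beta=m\leq g$, we get $k\leq(g+1+\beta)^2/(4\beta)\leq4g^2/m$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Set $v_i=16^{-i}$, $V_i=v_1+\dots+v_i$ and $V=\lim V_i$. Let $X_i$ be a disjoint union of $N_i$ equal rescaled copies of $W_*$ with total volume $v_i$, where $N_i$ is a fourth power to be chosen. If we arrange the copies in a cubical grid, then $X_i$ lies in a Euclidean ball of radius $O(2^{-i})$, independently of $N_i$. Place these balls so that they are disjoint and converge to a point. Let $X$ be the closure of the union of the $X_i$. It has volume $V$.

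Set $N_1=1$. For $i\geq2$, suppose that $N_1,\dots,N_{i-1}$ have been chosen, and put
\begin{equation*}
u=\sqrt{N_i/v_i},\qquad k=\lfloor u^2V_{i-1}\rfloor,\qquad\ell=k+N_i\leq u^2V_i.
\end{equation*}
By the Weyl law for $X_1\sqcup\dots\sqcup X_{i-1}$ and by \eqref{eq:excess},
\begin{equation*}
\calt_\ell(X_1\sqcup\dots\sqcup X_i)\geq2uV_{i-1}+4uv_i+o(u)\qquad(N_i\rightarrow\infty).
\end{equation*}
On the other hand,
\begin{equation*}
2\sqrt{\ell V}\leq u(V_i+V)=2uV_{i-1}+\big(2+\tfrac1{15}\big)uv_i.
\end{equation*}
We can therefore choose $N_i$ so large that
\begin{equation*}
\calt_\ell(X_1\sqcup\dots\sqcup X_i)\geq2\sqrt{\ell V}+i.
\end{equation*}

Suppose that $X$ fully fills $S^2(A)\times\Sigma_g(B)$. After rescaling the target, we may assume that $AB=V$. Monotonicity and Lemma \ref{lem:ruled} then give $i\leq(g+1)A+B$ for all $i\geq2$, which is absurd.
\end{proof}

\end{document}
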